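# A Gross–Zagier formula for $\mathrm U(n)\times \mathrm U(n+1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, we express Beilinson–Bloch heights of arithmetic diagonal cycles on unitary Shimura varieties through the central derivative of the complex Rankin–Selberg $L$-function of $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$. The formula is exact under the hypotheses of Disegni and Zhang's $p$-adic formula, with those on $p$ removed. For arbitrary ramification it holds modulo logarithms of bad primes. In the exact case, a simple central zero forces the diagonal cycle to be non-trivial in the Chow group.

## 1. Introduction

### 1.1. Setting

Let $F/F_0$ be a CM extension with $F_0\ne\mathbf Q$, let $\eta$ be its quadratic character, and let $\mathbf A$ be the adèles of $F_0$. Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be a cuspidal representation of $\mathrm{GL}_n(\mathbf A_F)\times \mathrm{GL}_{n+1}(\mathbf A_F)$ that is hermitian and of trivial weight [DZ, §1.1]. Assume
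$$\varepsilon(\tfrac12,\Pi_n\times\Pi_{n+1})=-1 .$$

By [DZ, Prop. 2.5.8], $\Pi$ determines an incoherent, totally definite pair of hermitian spaces $V=(V_n,\,V_{n+1}=V_n\oplus Fe)$ with $(e,e)=1$. Put $H=\mathrm U(V_n)\subset G=\mathrm U(V_n)\times \mathrm U(V_{n+1})$. There is a unique $H$-distinguished representation $\pi$ of $G(\mathbf A^\infty)$ with base change $\Pi$.

We use Tamagawa measures. We factor them so that the compact groups at infinity have volume $1$ and compact open subgroups have rational volume [DZ, Lemma 2.2.1].

For neat $K\subset G(\mathbf A^\infty)$, the Shimura variety $X_K/F$ is projective of dimension $2n-1$. Let $Y$ denote the Shimura varieties of $H$. For $f\in C_c^\infty(G(\mathbf A^\infty)/K,\overline{\mathbf Q})$, put $f^H(x)=\int_H f(hx)\,dh$ and
$$Z(f)=\sum_{x\in H(\mathbf A^\infty)\backslash G(\mathbf A^\infty)/K}f^H(x)\,[\,Y_{H\cap xKx^{-1}}\cdot x\,].$$
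This is a cycle of codimension $n$ on $X_K$. Omitting archimedean factors, put
$$\mathscr L(s)=\prod_{i=1}^{n+1}L(i,\eta^i)\cdot\frac{L(s,\Pi_n\times\Pi_{n+1})}{\prod_{\nu=n}^{n+1}L(1,\Pi_\nu,\mathrm{As}^{(-1)^\nu})},$$
$$J(f)=\prod_{v\nmid\infty}\mathscr L_v(\tfrac12)^{-1}\int_{H_v}\operatorname{tr}\big(\pi_v(h)\pi_v(f_v)\big)\,dh .$$

### 1.2. What was known

The arithmetic Gan–Gross–Prasad conjecture ([GGP, §27], refined in [X1]) relates the height of the $\pi$-part of $Z(f)$ to $\mathscr L'(\frac12)$.

* For $n=1$ it is the formula of Gross–Zagier [GZ] and Yuan–Zhang–Zhang [YZZ]. Xue [X1] treated endoscopic cases that reduce to Heegner points.
* W. Zhang [Z1] proposed a comparison of relative trace formulas. Its local identities at inert places are proved in [Z2, MZ, ZZ, LMZ], and the integral models come from [RSZ].
* Disegni and Zhang [DZ] proved a formula for $p$-adic heights and a $p$-adic $L$-function. It gives no information on the complex derivative.
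* At real places, Mihatsch–Sankaran–Yang [MSY] constructed explicit Gaussians. The recent preprint [P] compares derivatives of orbital integrals with periods of Green currents.
* Li and Liu [LL] proved results like ours for a different family, the Kudla cycles and standard $L$-functions.

To our knowledge, for cuspidal $\Pi$ and $n\ge2$, neither the complex height formula nor its non-vanishing consequence was known in any case.

### 1.3. Results

Call a prime $p$ *good* if it lies below no place ramified in $F/F_0$ and every $v\mid p$ satisfies one of the following:

* $v$ splits in $F$, and $\Pi_{n,v}$ or $\Pi_{n+1,v}$ is unramified;
* $v$ is inert, $p$ is odd, and $\Pi_{n,v},\Pi_{n+1,v}$ have trivial central characters and conductors $(0,0)$, $(0,1)$ or $(1,1)$.

Almost all primes are good. Under the hypotheses of the main theorems of [DZ], all primes are good. Fix a finite set $\Sigma$ of primes containing the bad ones, and put
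$$\Lambda_\Sigma=\sum_{p\in\Sigma}\overline{\mathbf Q}\log p .$$

For disjoint, homologically trivial cycles, the Beilinson–Bloch height [Be] is a sum of local terms $\langle Z_1,Z_2\rangle_w$ over the places $w$ of $F$. At a complex place the term is $\int_{Z_2}g_1$, where $dd^cg_1+\delta_{Z_1}=0$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. At a finite place it is $\log q_w$ times Beilinson's local index [LL, App. B]. Let $\langle\,,\rangle^\Sigma$ be the sum over the places not above $\Sigma$. Modulo $\Lambda_\Sigma$, it depends only on rational equivalence classes.

Admissible triples $(K,f_1,f_2)$ are defined in §2.2. For every $\Pi$ there is one with $J(f_1*f_2^\vee)\neq0$, where $f^\vee(x)=f(x^{-1})$. Let $\mathbb T$ be the spherical Hecke algebra over $\overline{\mathbf Q}$ at the split places outside a large finite set. Let $T\mapsto T(\pi)$ be its character on $\pi^K$, with kernel $\mathfrak m$.

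As in [DZ] and [LL], we use the endoscopic classification for unitary groups. Like them, we also assume the expected description of the Galois action on tempered cohomology ([DZ, Hyp. 11.1.2], [LL, Hyp. 6.6]). That hypothesis enters only through (I2) below, at places not above $\Sigma$ where $K_v$ is not hyperspecial.

**Theorem A.** *Let $(K,f_1,f_2)$ be admissible. There is $T_0\in\mathbb T\smallsetminus\mathfrak m$ with the following property. For all $T_1,T_2\in T_0\mathbb T$, the cycles $Z_1=Z(f_1*T_1)$ and $Z_2=Z(f_2*T_2^\vee)$ are disjoint and homologically trivial, and*
$$\operatorname{vol}(K)\,\langle Z_1,Z_2\rangle^\Sigma\equiv\frac{(-1)^n}{4}\,\mathscr L'(\tfrac12)\,T_1(\pi)T_2(\pi)\,J(f_1*f_2^\vee)\pmod{\Lambda_\Sigma}.$$
*If all primes are good, we may take $\Sigma=\emptyset$, and this is an equality for the full height.*

The sign $(-1)^n$ agrees with Beilinson's index conjecture.

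**Corollary B.** *Let $(K,f_1,f_2)$ be admissible with $J(f_1*f_2^\vee)\ne0$. If $\mathscr L'(\frac12)\notin\Lambda_\Sigma$, then $Z(f_1)$ is non-zero in the localization $\mathrm{CH}^n(X_K)_{\overline{\mathbf Q},\mathfrak m}$. In particular, if all primes are good,*
$$\operatorname{ord}_{s=1/2}L(s,\Pi_n\times\Pi_{n+1})=1\ \Longrightarrow\ \mathrm{CH}^n(X_K)^0_{\overline{\mathbf Q},\mathfrak m}\neq0 .$$

To speak of the $\pi$-part of an arbitrary cycle, the conjecture itself presupposes general conjectures of Beilinson and Bloch. The following form suffices.

**(BB)** The height pairing is defined on all of $\mathrm{CH}^n(X_K)^0$, and Hecke operators act on this group through their action on $H^{2n-1}(X_K)$.

The second part follows from injectivity of the Abel–Jacobi map. We do not prove (BB), and neither Theorem A nor Corollary B uses it.

**Corollary C.** *Assume that all primes are good and that (BB) holds. Then the refined arithmetic Gan–Gross–Prasad conjecture holds for $\pi$: for all $K,f_1,f_2$,*
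$$\operatorname{vol}(K)\,\big\langle Z(f_1)_{\mathfrak m},Z(f_2)_{\mathfrak m^\vee}\big\rangle=\frac{(-1)^n}{4}\,\mathscr L'(\tfrac12)\,J(f_1*f_2^\vee).$$

### 1.4. Method

We use the central device of [DZ]. One inserts into the Jacquet–Rallis trace formula a Gaussian that isolates $\Pi$ and has algebraic Hecke coefficients. At two split places one takes functions of Iwahori level with plus- and minus-regular support. This removes all singular orbits and retains control of the integral models.

In the $p$-adic setting, only the values of archimedean orbital integrals matter. We also need their derivatives. These change when a Gaussian is multiplied by the entire function that isolates $\Pi$, so a local identity for one Gaussian is not enough.

Section 3 proves such a local identity. It is of the same kind as the result of [P], which also passes through an incidence section on the Lie algebra, and we claim no priority for it. We give a complete proof by a heat equation and do not use [P]. The new steps are in §§4–5, where we carry the identity through multipliers and show that all resulting correction terms vanish globally.

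## 2. Results used

### 2.1. Orbital integrals

We follow [DZ, §3]. Let $G'$ be $\mathrm{Res}_{F/F_0}(\mathrm{GL}_n\times\mathrm{GL}_{n+1})$ modulo its split centre. It contains $H_1=\mathrm{Res}_{F/F_0}\mathrm{GL}_n$ and $H_2=\mathrm{PGL}_n\times\mathrm{PGL}_{n+1}$. Let $\mathbf B$ be the categorical quotient $H_1\backslash G'/H_2$.

For an element of $G'$ or of a unitary group $G^{V'}$, put $\gamma_\star=\gamma_n^{-1}\gamma_{n+1}$. Regular semisimple (rs) elements $\gamma\in G'$ and $\delta\in G^{V'}$ *match* if $\gamma_\star\bar\gamma_\star^{-1}$ and $\delta_\star$ are $\mathrm{GL}_n$-conjugate. Each rs orbit $\gamma$ matches an orbit for exactly one pair $V_\gamma$. Locally, put
$$O(\gamma,f',s)=\kappa(\gamma)\iint f'(h_1^{-1}\gamma h_2)\,|\det h_1|_F^s\,\eta(h_2)\,dh_1dh_2,\qquad \mathrm{Orb}(\delta,f)=\iint f(h\delta h')\,dh\,dh' .$$
The transfer factor $\kappa(\gamma)$ is $\eta'(D^+(\gamma_\star\bar\gamma_\star^{-1}))$ times a character of $\det\gamma_\star$. Here $\eta'$ extends $\eta$ to $F$, and $D^+(x)=\det(e^t,e^tx,\dots,e^tx^n)$. The square of $\kappa$ is constant, and $\prod_v\kappa_v=1$ on rational points.

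Write $O$ and $\partial O$ for the value and derivative at $s=0$. We say that $f'$ *matches* a function $f$ on $G^{V'}$ if $O(\gamma,f')=\mathrm{Orb}(\delta,f)$ when $V_\gamma=V'$, and $O(\gamma,f')=0$ otherwise. We call $f'$ *null* if $O(\cdot,f')=0$.

For a non-split place $v$, let $V(v)$ be the coherent pair that differs from $V$ only at $v$. If $v\mid\infty$, then $V(v)_n$ has signature $(n-1,1)$ at $v$.

### 2.2. Admissible triples

A triple $(K,f_1,f_2)$ is *admissible* if $K=\prod K_v$ is neat, the $f_i$ are $\overline{\mathbf Q}$-valued bi-$K$-invariant pure tensors, and the following hold.

* At inert $v$ not above $\Sigma$, we have $f_{i,v}=\mathbf 1_{K_v}$. The group $K_v$ is relative selfdual hyperspecial if $\Pi_v$ is unramified, and is the vertex parahoric of [DZ, Lemma 3.6.9] otherwise.
* At split $v$ not above $\Sigma$, either one factor of $K_v$ is maximal and the other is a principal congruence subgroup, or both are Iwahori and $\Pi_v$ is unramified.
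* There are two split places $v_\pm$ where $f_{2,v}=\mathbf 1_{K_v}$, the function $f_{1,v}$ is supported on elements with trivial $H\times H$-stabilizer, and $f_{1,v}$ matches a function with $\pm$-regular support [DZ, §3.3].

**(I1)** *There is an admissible triple with $J(f_1*f_2^\vee)\ne0$.*

The local choices are those in the proof of [DZ, Lemma 12.2.1], which rests on Lemma 3.6.9 and Proposition 4.3.1 there. Above $\Sigma$ there is no constraint. To make $K$ neat, shrink each factor at its own auxiliary split place.

Put $f=f_1*f_2^\vee$ and fix a matching $f'^\infty=\otimes f'_v$. At $v_\pm$ use the functions above, rescaled. At inert places not above $\Sigma$ use the multiples of characteristic functions in [DZ, Props. 3.5.5, 3.5.6].

Above $\Sigma$ we may take $f_v'$ to be $\overline{\mathbf Q}$-valued. Indeed, orbital integrals are finite sums with algebraic coefficients, so a $\overline{\mathbf Q}$-linear retraction $\mathbf C\to\overline{\mathbf Q}$ preserves matching.

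Let $\mathbb T'$ be the spherical Hecke algebra of $G'$ at the places of $\mathbb T$. Base change gives a surjection $\mathbb T'\to\mathbb T$ compatible with matching. When we multiply $f$ by an element of $\mathbb T$, we multiply $f'^\infty$ by a lift of it. For finite $v$ put
$$\partial I_v(f)=\sum_{\gamma:\,V_\gamma=V(v)}\partial O(\gamma,f_v')\,\mathrm{Orb}(\delta,f^v),$$
with $\partial I_v=0$ if $v$ splits. The sum is finite, because the contributing rational points lie in a compact subset of $\mathbf B(\mathbf A)$. Hence
$$\partial I_v(f*T)\in\Lambda_\Sigma\qquad\text{for $v$ above $\Sigma$ and } T\in\mathbb T.\tag{1}$$

**(I2) Finite places.** *There is $T_{\rm fin}\in\mathbb T\smallsetminus\mathfrak m$ such that, for $T_1,T_2\in T_{\rm fin}\mathbb T$, the cycles $Z_1,Z_2$ are disjoint and homologically trivial, and for every finite $v$ not above $\Sigma$,*
$$\operatorname{vol}(K)\sum_{w\mid v}\langle Z_1,Z_2\rangle_w=\partial I_v(f*T_1*T_2).$$

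This combines [DZ, Prop. 9.4.2, Lemma 11.4.5, Props. 11.4.6 and 11.5.1, Thm. 12.1.1]. Some of these statements concern $p$-adic heights away from $p$. They are proved by identifying Beilinson's index with an intersection number [LL, Props. B.10, B.13]. They therefore apply here, with the quantity $\lambda(\varpi_w)$ of [DZ] replaced by $-\log q_w$.

The element $T_{\rm fin}$ and its transpose are chosen to kill $H^{2n}$ of $X_K$ and of finitely many integral models. It can be taken with algebraic coefficients: the relevant Hecke eigenvalues occur on $X_K$ or on smooth projective strata of the special fibres, so they are algebraic by [KMe].

### 2.3. Multipliers

Let $\mathcal M$ be the multiplier algebra of [BLZZ, §2] for $G'_\infty$. It consists of the Weyl-invariant entire functions of the infinitesimal character that have polynomial growth on all tubes around certain finitely many real subspaces. Each $\mu\in\mathcal M$ acts continuously on the Schwartz space $\mathcal S(G'_\infty)$, with $\sigma(\mu\star f')=\mu(\sigma)\sigma(f')$ for irreducible $\sigma$.

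Let $\lambda_0$ be the infinitesimal character of $\Pi_\infty$. Let $\mathfrak a$ be the ideal of Weyl-invariant polynomials vanishing at $\lambda_0$.

**(I3)** *Restriction along base change makes $\mathcal M$ act on the Schwartz spaces of the unitary groups, and this action preserves matching* ([BLZZ, Prop. 4.8], [DZ, Prop. 3.5.3]).

**(I4)** *For each level $K'$ there is $\mu\in\mathbb T'\otimes\mathcal M$ with $\mu(\Pi)=1$ such that $\mu\star f'$ maps $L^2(G'(F_0)\backslash G'(\mathbf A))$ into $\Pi$, for all Schwartz functions $f'$ of level $K'$. One can arrange that $\mu(\lambda_0)\in\mathbb T'$ has algebraic coefficients* [DZ, §4.4].

**(I5)** *On a real unitary group, the Schwartz functions matched by some Schwartz function on $G'$ are dense* [X2].

### 2.4. The trace formula

For a Schwartz function $f'$ on $G'(\mathbf A)$ with the chosen components at $v_\pm$, put
$$I(f',s)=\sum_{\gamma\in\mathbf B_{\rm rs}(F_0)}O(\gamma,f',s).$$

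The sum and the integrals converge absolutely, locally uniformly in $s$. To see this, choose the representatives $\gamma$ using finitely many algebraic local sections of the torsor $G'_{\rm rs}\to\mathbf B_{\rm rs}$. Then $\gamma,h_1,h_2$ are rational functions of $x=h_1^{-1}\gamma h_2$. Their denominators are invariant, so they take values in $F_0^\times$. By the product formula, the heights of $\gamma,h_1,h_2$ are bounded by a power of the height of $x$ (compare [BP1, App. A]).

The support conditions at $v_\pm$ exclude all other rational orbits. So $I(f',s)$ is the Jacquet–Rallis integral of the automorphic kernel.

**(I6)** *Let $\mu$ be as in (I4), and let $f'=\mu\star(f'_\infty\otimes f'^\infty)$. Then $I(f',0)=0$. If $f'_\infty$ matches the constant $1$ on the compact group, then*
$$I'(f',0)=\tfrac{(-1)^n}4\,\mathscr L'(\tfrac12)\,J(f).$$

Indeed, only $\Pi$ contributes. The factorization [DZ, Prop. 3.2.3], with the same Rankin–Selberg unfolding for the character $|\cdot|^s$, gives $\frac14\mathscr L(\frac12+s)$ times local characters. We have $\mathscr L(\frac12)=0$. By spectral matching [DZ, §3.5], at $s=0$ the local characters equal the unitary ones times
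$$\eta_v'((-1)^{n+1}\tau)^{\binom{n+1}2}\,\eta_v(\operatorname{disc}V_n)^n\,\omega_{\Pi_v}(\tau),$$
where $\tau\in F^\times$ has trace zero. Since $V$ is incoherent, the product of these factors is $(-1)^n$.

## 3. The archimedean identity

In this section the base field is $\mathbf R$. Let $B^q$ be the set of rs orbits for which $V_n$ has signature $(n-q,q)$. When $q=1$, let $D_\nu$ be the ball of negative lines in $V_\nu$, with tautological bundle $L$.

### 3.1. Thom forms and Green forms

For a section $\sigma$ of an oriented Euclidean bundle of rank $r$ with connection, let $U(\sigma)$ be the Mathai–Quillen form [MQ]. In rank one it is $\pi^{-1/2}e^{-\sigma^2}d\sigma$. It is closed, multiplicative in direct sums, and equal to $e^{-|\sigma|^2}$ times a polynomial in $\nabla\sigma$ and the curvature. The form $\partial_tU(t\sigma)$ has a primitive with the same Gaussian decay. For transversal $\sigma$, we have $U(t\sigma)\to\delta_{\sigma=0}$ as $t\to\infty$.

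Suppose the bundle is a family of maximal negative subspaces $W_-$ of a fixed quadratic space $W$, and $\sigma=w_-$ is the projection of a fixed $w\in W$. Then $U$ is the normalized Kudla–Millson form [KM, Br]:
$$U(w_-)=\pi^{-r/2}e^{-|w_-|^2}\exp(-\Delta_+/4)(\nabla\sigma_1\wedge\dots\wedge\nabla\sigma_r).$$
Here $\Delta_\pm$ is the Euclidean Laplacian of $W_\pm$, and $\nabla\sigma$ is linear in $w_+$. The Laplacian of $W$ is $\Delta=\Delta_+-\Delta_-$, so
$$4\,\partial_\tau U(w_-/\sqrt\tau)=-\Delta\, U(w_-/\sqrt\tau).\tag{2}$$

For a holomorphic section of a hermitian bundle of complex rank $r$, there is an $(r-1,r-1)$-form $\nu(\sigma)$ of the same Gaussian shape ([BGS, §3], [GS, §2]). It satisfies
$$t\partial_tU(t\sigma)=-2\,dd^c\nu(t\sigma),\qquad \nu(\sigma\oplus\sigma')=\nu(\sigma)U(\sigma')+U(\sigma)\nu(\sigma'),\tag{3}$$
and $\nu=e^{-|\sigma|^2}$ for $r=1$. For transversal $\sigma$, the form
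$$g(\sigma)=2\int_1^\infty\nu(t\sigma)\,\frac{dt}t$$
satisfies $dd^cg(\sigma)+\delta_{\sigma=0}=U(\sigma)$.

### 3.2. Laplace integrals

Let $\mathcal O$ and $N$ be real analytic manifolds. Let $y:\mathcal O\times N\to[0,\infty)$ be analytic, with $(\mathrm{pr}_{\mathcal O},y)$ proper. Suppose that each $y(x,\cdot)$ has exactly one critical point, a non-degenerate minimum with value $y_0(x)$. A *Laplace integral* is a finite sum
$$\Phi(x,t)=\sum_kt^k\int_Ne^{-t^2y(x,\cdot)}\,m_k(x,\cdot)$$
with analytic densities $m_k$, converging absolutely and locally uniformly for $t>0$.

**Lemma 1.** *(a) If $y_0=0$, then $\Phi$ has an asymptotic expansion in powers of $t^{-1}$, locally uniformly in $x$. Two such Laplace integrals with the same expansion are equal.*

*(b) Let $\mathcal O$ be connected. If two Laplace integrals agree for all $t$ and all $x$ in a non-empty open set, they agree everywhere.*

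*Proof.* We have $t^{-1}=\pi^{-1/2}\int_{\mathbf R}e^{-t^2v^2}dv$. Replacing $N$ by $N\times\mathbf R^{k_0-k}$ in the $k$-th term, we make all powers of $t$ equal to a given large $k_0$. Pushing forward along $\rho=\sqrt{y-y_0}$ gives
$$\Phi(x,t)=t^{k_0}e^{-t^2y_0(x)}\int_0^\infty e^{-t^2\rho^2}b(x,\rho)\,d\rho .$$
The function $y_0$ is analytic. The function $b$ is analytic for $\rho>0$, where we integrate along a proper analytic submersion. It is analytic at $\rho=0$ by the analytic Morse lemma and polar coordinates.

In (a), the expansion is equivalent to the Taylor series of $b(x,\cdot)$ at $0$, which determines $b$.

In (b), we use injectivity of the Laplace transform. If one of the two functions $b$ vanishes identically, the other vanishes on an open set, hence identically. Otherwise, for generic $x$ the inverse transforms have support $[y_0(x),\infty)$. So the two functions $y_0$ agree on an open set, hence everywhere. The same then follows for the two functions $b$. ∎

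### 3.3. The Lie algebra

Let $\mathrm{GL}_n(\mathbf R)$ act by conjugation on $x'=\left(\begin{smallmatrix}A&b\\c&d\end{smallmatrix}\right)\in M_{n+1}(\mathbf R)$, with quadratic form $\operatorname{tr}x'^2$. The entry $d$ plays no role below. Over $\mathcal P=\mathrm{GL}_n^+(\mathbf R)/\mathrm{SO}(n)$, take the negative subspaces $W_-(h)=h\,\mathfrak{so}_{n+1}h^{-1}$. Their dimension is $\dim\mathcal P$. For rs $x'$ put
$$O(x',s)=\operatorname{sgn}D^+(x')\int_{\mathcal P}U(x'_-)\,(\det h)^{2s}.$$
This is the orbital integral, against $\operatorname{sgn}(\det h)|\det h|^{2s}$, of the function $\phi(x')$ obtained by evaluating $U(x'_-)$ at the base point. It is the construction of [MSY].

On the unitary side take $q=1$. For $M\in\operatorname{End}(V_{n+1})$, let $\sigma_M$ be the holomorphic section $\ell\mapsto M\ell \bmod L$ of $\operatorname{Hom}(L,V_{n+1}/L)$ over $D_n$. Give this bundle twice its natural metric. It is then the family of negative subspaces in the space of self-adjoint operators, and $\sigma_x=x_-$ for self-adjoint $x=\left(\begin{smallmatrix}A&u\\u^*&d\end{smallmatrix}\right)$. For rs $x$ put
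$$\mathrm{Int}(x)=\int_{D_n}g(\sigma_x).$$
For $q\geq2$ put $\mathrm{Int}=0$.

On both sides we have
$$|x_-(h)|^2=\tfrac12\big(\|h^{-1}xh\|^2-\operatorname{tr}x^2\big).\tag{4}$$
The action on the rs locus is free and proper. So $\|h^{-1}xh\|$ grows like a positive power of $\|h\|$, locally uniformly in $x$. This justifies the differentiations and uses of Stokes' theorem below. Along a geodesic, $\|h^{-1}xh\|^2$ is a non-constant sum of exponentials with positive coefficients. Thus (4) has positive Hessian and is a phase function as in §3.2.

**Proposition 2.** *For a suitable orientation, $O(x',0)$ equals $1$ on $B^0$ and $0$ elsewhere. On $B^q$ with $q\ge1$, we have $\partial O(x')=\mathrm{Int}(x)$.*

*Proof.* Each $B^q$ is connected, since the non-rs locus $\det(u,Au,\dots,A^{n-1}u)=0$ has real codimension two.

The section $x'_-$ vanishes at $h$ exactly when $S=(hh^t)^{-1}$ solves $SA=A^tS$ and $Sb=c^t$. This linear system has a unique symmetric solution. Its Gram matrix in the basis $A^ib$ is $(cA^{i+j}b)$, so its signature is $(n-q,q)$. Hence $x'_-$ has one transversal zero if $q=0$, and none otherwise. The integral of $U(tx'_-)$ is independent of $t$. Letting $t\to\infty$ proves the first claim. In particular, $\partial O$ is invariant under conjugation when $q\ge1$.

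Fix $q\ge1$. Write $u$ also for $(b,c)$. The bundles split according to the two blocks, so $U(x_-)=U_AU_u$ on both sides.

*Step 1: differentiate in $u$.* Put
$$\alpha_1(\tau)=r\partial_r\big|_{r=1}\partial O(A/\sqrt\tau,ru),\qquad\alpha_2(\tau)=r\partial_r\big|_{r=1}\mathrm{Int}(A/\sqrt\tau,ru).$$
For $q=1$, let $a_1(t,r)=\int\nu_{tA}U_{ru}$ and $a_2(t,r)=\int U_{tA}\nu_{ru}$. By (3),
$$\mathrm{Int}(A,ru)=2\int_1^\infty(a_1+a_2)(t,tr)\,\frac{dt}t .$$
By (3) and Stokes' theorem, $r\partial_ra_1=t\partial_ta_2$. Therefore
$$\alpha_2(\tau)=-2\int_{D_n}U_{A/\sqrt\tau}\;\nu_u .$$

By (2), both $\alpha_i$ satisfy $4\partial_\tau\alpha=-\Delta_A\alpha$, where $\Delta_A$ is the Laplacian of $\operatorname{tr}A^2$. The two spaces are real forms of one complex representation, with the same invariants and the same quadratic form. So $\Delta_A$ induces the same differential operator on $B^q$ from either side.

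*Step 2: initial values.* Let $\mathcal O\subset B^q$ be the open set where $A$ has distinct real eigenvalues. Take $A$ diagonal and $c=(1,\dots,1)$. Then exactly $q$ of the $b_i$ are negative.

As $\tau\to0$, the form $U_{A/\sqrt\tau}$ on $\mathcal P$ concentrates on the torus $h=\operatorname{diag}(e^{v_i})$. There $U_u=\bigwedge_iU(\sigma_i)$, with $\sigma_i=(e^{v_i}-b_ie^{-v_i})/\sqrt2$. The limiting orbital integral is
$$\prod_i\int_{\mathbf R}U(r\sigma_i)\,e^{2sv_i},$$
as for the partial Gaussians of [Z2]. The orientation sign does not depend on $b$, and it is $+1$ by the case $q=0$.

At $s=0$, the $i$-th factor is $1$ if $b_i>0$ and $0$ if $b_i<0$. In the second case, after a translation, $r\sigma_i=R\cosh v$ with $R^2=2r^2|b_i|$. Integration by parts gives
$$r\partial_r\int2v\,U(r\sigma_i)=-\frac2{\sqrt\pi}\int R\cosh v\;e^{-R^2\cosh^2v}\,dv=-2e^{-R^2}.$$
So $\alpha_1(0)=0$ if $q\ge2$. If $q=1$ and $b_j<0$, then $\alpha_1(0)=-2e^{-2|b_j|}$.

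On $D_n$, the form $U_{A/\sqrt\tau}$ concentrates at the negative eigenline of $A$, where $|\sigma_u|^2=2|b_j|$. Thus $\alpha_1(0)=\alpha_2(0)$ on $\mathcal O$ for every $q\ge1$.

*Step 3: uniqueness.* Over $\mathcal O$, both $\alpha_i$ are Laplace integrals in $t=\tau^{-1/2}$, with phase $|A_-|^2$ and $y_0=0$. For $\alpha_2$ this follows from the convexity argument above, since $A$ has compact centralizer.

For $\alpha_1$, write $h=h_0h_1$ with $h_0$ diagonal and $h_1$ upper unipotent. The phase is $\frac12\|h_1^{-1}Ah_1-A\|^2$. The map $h_1\mapsto h_1^{-1}Ah_1-A$ is an analytic isomorphism onto the strictly upper triangular matrices. Integrate over $h_0$ first. Up to factors polynomial in $h_1,h_0^{\pm1},\log h_0$, the integrand is
$$\exp\big(cb-\tfrac12|h_1^{-1}h_0^{-1}b|^2-\tfrac12|ch_0h_1|^2\big).$$
Both quadratic forms keep a positive definite real part for $(h_1,b)$ in a complex neighbourhood. So the resulting densities are analytic.

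The derivatives of $\alpha_i$ are again Laplace integrals. Hence the expansions $\alpha_i\sim\sum_k c_{i,k}\tau^{k/2}$ may be differentiated termwise. The heat equation gives $2k\,c_{i,k}=-\Delta_Ac_{i,k-2}$. Thus $c_{i,0}$ determines all coefficients. Step 2 and Lemma 1(a) give $\alpha_1=\alpha_2$ on $\mathcal O$.

*Step 4: continuation.* We have shown that $(\partial O-\mathrm{Int})(A,ru)$ is independent of $r$ on $\mathcal O$. Consider the non-empty open cone in $\mathcal O$ where $cb=(u,u)<0$. There $|u_-|^2\ge2|cb|$ on both symmetric spaces, so both terms tend to $0$ as $r\to\infty$. Hence $\partial O=\mathrm{Int}$ on this cone.

The functions $t\partial_t\,\partial O(tx')$ and $t\partial_t\,\mathrm{Int}(tx)$ are Laplace integrals locally on $B^q$, with phase (4). For $q=1$ the second one is $-2\int\nu(t\sigma_x)$. By Lemma 1(b) and connectedness, they agree on all of $B^q$. Finally, $\partial O(tx')$ and $\mathrm{Int}(tx)$ tend to $0$ as $t\to\infty$, because the sections have no zeros. ∎

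### 3.4. Changing the Green form

**Lemma 3.** *In a bounded double complex with exact rows and columns, $\ker\partial\bar\partial=\operatorname{im}\partial+\operatorname{im}\bar\partial$.*

*Proof.* Let $Z^p=\ker\partial\subset C^{p,\bullet}$. The sequences $0\to Z^p\to C^{p,\bullet}\to Z^{p+1}\to0$ show by induction that $(Z^p,\bar\partial)$ is exact. If $\partial\bar\partial x=0$, then $\bar\partial x=\bar\partial y$ for some $y\in Z^p=\operatorname{im}\partial$. Then $x-y\in\operatorname{im}\bar\partial$. ∎

**Lemma 4.** *Let $H$ act properly and holomorphically on a complex manifold, and let $Z$ be a closed invariant subset. Let $T$ be an invariant current of pure type, smooth off $Z$, with $dd^cT$ smooth. Then $T=\beta+\partial a+\bar\partial a'$, where $\beta,a,a'$ are invariant, $\beta$ is smooth, and $a,a'$ are smooth off $Z$.*

*Proof.* Consider the double complex of invariant currents smooth off $Z$, modulo smooth forms. Choose an invariant hermitian metric. The elliptic operators $\Delta_\partial$ and $\Delta_{\bar\partial}$ have invariant, properly supported parametrices, obtained by averaging with a cut-off function. Parametrices are pseudolocal, so both Laplacians are invertible on our complex. Its rows and columns are therefore exact, and Lemma 3 applies. ∎

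### 3.5. The group

Take $q=1$ and put $D=D_n\times D_{n+1}$. The diagonal $D_H\cong D_n$ is the transversal zero locus of the section $\sigma:L_{z'}\to V_{n+1}/L_z$ at $(z,z')\in D$.

Fix a smooth function $\chi_0$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put $g_0(\sigma)=\chi_0(|\sigma|^2)g(\sigma)$. On $D$ this defines an $H$-invariant Green form $g_0$, with
$$dd^cg_0+\delta_{D_H}=\omega,\qquad\omega\text{ smooth}.$$
Both forms have compact support modulo $H$. For rs $\delta$ put
$$\mathrm{Int}(\delta)=\int_{D_H}\delta^*g_0=\int_{D_n}g_0(\sigma_{\delta_\star}).$$
The integrand is smooth and compactly supported.

**Proposition 5.** *There are $f^0\in\mathcal S(G'(\mathbf R))$ and $\psi\in\mathcal S(\mathrm U(n-1,1)\times \mathrm U(n,1))$ such that $f^0$ matches the constant $1$ on the compact group, and*
$$\partial O(\gamma,f^0)=\begin{cases}\mathrm{Int}(\delta)+\mathrm{Orb}(\delta,\psi)&\text{on }B^1,\\0&\text{on }B^q,\ q\ge2.\end{cases}$$

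*Proof.* For $|\zeta|=1$, consider the Cayley map $c_\zeta(x)=\zeta+2i\zeta(x-i)^{-1}$. On both sides it is an equivariant isomorphism from the locus $\det(x^2+1)\ne0$ onto the locus $\det(\,\cdot-\zeta)\ne0$. The latter loci cover $\mathbf B(\mathbf R)$. Choose finitely many $\chi_\zeta\in C_c^\infty(\mathbf B(\mathbf R))$ supported in them. We require $\chi=\sum\chi_\zeta$ to equal $1$ near the images of the compact group $\mathrm U(n+1)$ and of the stabilizer in $\mathrm U(n,1)$ of a base point $z_0\in D_n$.

Row operations give $D^+(c_\zeta(x'))=\mathrm{const}\cdot\det(x'-i)^{-n}D^+(x')$. So if $\gamma_\star\bar\gamma_\star^{-1}=c_\zeta(x')$, then $\kappa(\gamma)=k_\zeta(\gamma_\star)\operatorname{sgn}D^+(x')$, with $k_\zeta$ smooth and of absolute value one.

By (4), $\chi_\zeta\phi$ is a Schwartz function on $\mathrm{GL}_{n+1}(\mathbf C)/\mathrm{GL}_{n+1}(\mathbf R)$. Integration along the fibres is surjective on Schwartz spaces [AG]. So $\chi_\zeta\phi$ is the fibre integral of $k_\zeta b_\zeta$ for some Schwartz function $b_\zeta$. Take $a\in C_c^\infty(\mathrm{GL}_n(\mathbf C))$ of integral one. Let $f^0$ be the push-forward to $G'$ of $a(\gamma_n)\sum_\zeta b_\zeta(\gamma_\star)$. Then
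$$O(\gamma,f^0,s)=(1+O(s))\sum_\zeta\chi_\zeta(\gamma)\,O(x'_\zeta,s).$$
By Proposition 2, it remains to show that $\mathrm{Int}(\delta)-\sum\chi_\zeta\,\mathrm{Int}(x_\zeta)$ is the orbital integral of a Schwartz function, where $\delta_\star=c_\zeta(x_\zeta)$. This difference is the integral over $D_n$ of
$$(1-\chi)\,g_0(\sigma_{\delta_\star})+\sum_\zeta\chi_\zeta\cdot\big(g_0(\sigma_{\delta_\star})-g(\sigma_{x_\zeta})\big).$$
At $z_0$, the first term is a smooth, compactly supported function of $\delta_\star$.

For the other terms put $M=x_\zeta-i$. Then $\sigma_{x_\zeta}=\sigma_M$ and $\sigma_{\delta_\star}=2i\zeta\,\sigma_{M^{-1}}$. On the complex manifold $\mathrm{GL}(V_{n+1})\times D_n$, these two holomorphic sections cut out transversally the same submanifold $\{ML=L\}$. Lemma 4 gives
$$g_0(2i\zeta\,\sigma_{M^{-1}})-g(\sigma_M)=\beta+\partial a+\bar\partial a'.$$
After changing $\beta$, we may multiply $a$ and $a'$ by $\chi_0(|\sigma_M|^2)$. For rs $x_\zeta$ they are then smooth and compactly supported on $\{M\}\times D_n$, so they contribute nothing to the integral.

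At $z_0$, the form $\chi_\zeta\beta$ is smooth in $\delta_\star$. By (4), outside a compact set it equals $-\chi_\zeta\,g(\sigma_{x_\zeta})$, which has Gaussian decay. It is therefore a Schwartz function of $\delta_\star$. By invariance, its integral over $D_n$ is an orbital integral. ∎

## 4. Multipliers

Return to $F_0$, and let $f^0\in\mathcal S(G'_\infty)$ be the tensor product of the functions of Proposition 5. For $v\mid\infty$, write $G^{(v)}=\mathrm U(n-1,1)\times \mathrm U(n,1)$ for the non-compact factor of $G^{V(v)}_\infty$. We regard functions on $G^{(v)}$ as constant along the compact factors.

Let $B(V')$ be the set of archimedean rs orbits with $V_\gamma=V'$. For $V'\ne V_\infty$, the Leibniz rule gives
$$\partial O(\gamma,f^0)=\mathrm{Int}(\delta)+\mathrm{Orb}(\delta,\psi)\ \text{ on }B(V(v)_\infty),\qquad \partial O(\gamma,f^0)=0\ \text{ on all other }B(V').\tag{5}$$

For an $(n-1,n-1)$-form $\beta$ on $D$, let $\beta^\flat(x)$ be the value of $x^*\beta$ on a fixed top-degree tangent multivector of $D_H$ at the base point. We normalize it so that
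$$\int_{D_H}x^*\beta=\int_H\beta^\flat(xh)\,dh .$$
Polynomial multipliers act as bi-invariant differential operators, and they act on forms coefficientwise. The ideal $\mathfrak a$ acts through the augmentation ideal of the centre of $U(\mathfrak g)$, where $\mathfrak g$ is the complexified Lie algebra of $G^{(v)}$.

**Lemma 6.** *There is $N$ such that, for each $z\in\mathfrak a^N$, there are $G^{(v)}$-invariant differential operators $Q_z,R_z,R'_z$ with*
$$z\star\beta=Q_z\,dd^c\beta+\partial R_z\beta+\bar\partial R_z'\beta$$
*for all $(n-1,n-1)$-forms $\beta$.*

*Proof.* Write $\mathfrak g=\mathfrak k\oplus\mathfrak p^+\oplus\mathfrak p^-$, with maximal compact subgroup $K_\infty$. The $(\mathfrak g,K_\infty)$-modules
$$P^{p,q}=U(\mathfrak g)\otimes_{U(\mathfrak k)}(\wedge^p\mathfrak p^+\otimes\wedge^q\mathfrak p^-)$$
are projective. For any module $E$, the spaces $C^{p,q}(E)=\operatorname{Hom}(P^{p,q},E)$ form a double complex. When $E$ consists of functions on the group, it is the complex of differential forms.

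The $\bar\partial$-cohomology is $\operatorname{Hom}_{K_\infty}(\wedge^p\mathfrak p^+,H^\bullet(\mathfrak p^-,E))$. By Casselman–Osborne [CO], the centre of $U(\mathfrak g)$ acts on $\mathfrak p^-$-cohomology through the centre of $U(\mathfrak k)$. Since $\wedge^p\mathfrak p^+=H^p(\mathfrak p^-,\mathbf C)$, the ideal $\mathfrak a$ kills the $\bar\partial$-cohomology. It kills the $\partial$-cohomology in the same way.

Invert each of finitely many generators of $\mathfrak a$ and apply Lemma 3. It follows that every element of $\ker\partial\bar\partial$ is sent into $\operatorname{im}\partial+\operatorname{im}\bar\partial$ by some power $\mathfrak a^N$.

Apply this to $E=\operatorname{coker}(P^{n,n}\to P^{n-1,n-1})$ and to the quotient map, viewed as an element of $C^{n-1,n-1}(E)$. By projectivity, the two primitives lift to maps into $P^{n-1,n-1}$. These lifts define $R_z$ and $R'_z$. The remaining difference lands in the image of $P^{n,n}$, and lifting it defines $Q_z$. ∎

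The next lemma differentiates the geometric side of Beuzart-Plessis's local trace formula [BP2].

**Lemma 7.** *Let $f'\in\mathcal S(G'_\infty)$ be null. Suppose that $\partial O(\gamma,f')=\mathrm{Orb}(\delta,\varphi)$ on $B(V')$, with $\varphi\in\mathcal S(G^{V'})$. Then, for every $\mu\in\mathcal M$,*
$$\partial O(\gamma,\mu\star f')=\mathrm{Orb}(\delta,\mu\star\varphi)\quad\text{on }B(V').$$

*Proof.* Give the orbit space the quotient measure from $G'_\infty$. On $B(V')$ it is proportional to the quotient measure from $G^{V'}$, since both come from the invariant volume form of $\mathrm{GL}_{n+1}$ modulo conjugation by $\mathrm{GL}_n$ (see [BP2, §5]).

Since $f'$ is null, $\partial O(\gamma,f')$ depends only on the orbit of $\gamma$. For $f''\in\mathcal S(G'_\infty)$, unfolding gives, up to a fixed constant,
$$\int\partial O(\gamma,f')\,O(\gamma,f'')\,d\gamma=\iint\Big(\int_{G'_\infty}f'(h_1^{-1}xh_2)f''(x)\,dx\Big)\log|\det h_1|\;\eta(h_2)\,dh_1dh_2.\tag{6}$$

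The triple integral converges absolutely. After taking absolute values and integrating over $x$ and $h_2$, we get a function of $h_1$ bounded by a matrix coefficient of two spherical vectors of $L^2(G'_\infty/H_{2,\infty})$. This representation is tempered [BP2]. So the coefficient is $O(\Xi(h_1))$ by [CHH], where $\Xi$ is Harish-Chandra's function. The function $\Xi$ times any power of $\log\|h_1\|$ is integrable on $H_{1,\infty}$, by strong temperedness of the Gan–Gross–Prasad pair. The same estimate justifies
$$\int\mathrm{Orb}(\delta,\varphi)\,\mathrm{Orb}(\delta,\varphi')\,d\delta=\iint\Big(\int_{G^{V'}}\varphi(hxh')\varphi'(x)\,dx\Big)dh\,dh'.\tag{7}$$

In the inner integrals of (6) and (7), the transpose of $\mu\star$ is $\mu^\vee\star$, where $\mu^\vee(\lambda)=\mu(-\lambda)$.

Take $\varphi'\in C_c^\infty(G^{V'}_{\rm rs})$ and a matching $f''$ with compact support above $B(V')$. By (I3), $\mu\star f'$ is null and $\mu^\vee\star f''$ matches $\mu^\vee\star\varphi'$. Integrating over $B(V')$, we obtain
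$$\begin{aligned}\int\partial O(\mu\star f')\,\mathrm{Orb}(\varphi')&=\int\partial O(f')\,\mathrm{Orb}(\mu^\vee\star\varphi')\\&=\int\mathrm{Orb}(\varphi)\,\mathrm{Orb}(\mu^\vee\star\varphi')=\int\mathrm{Orb}(\mu\star\varphi)\,\mathrm{Orb}(\varphi').\end{aligned}$$
The functions $\mathrm{Orb}(\varphi')$ exhaust $C_c^\infty(B(V'))$, so the lemma follows. ∎

For $z\in\mathfrak a^N$, choose $\psi_z\in C_c^\infty(G^{(v)})$ with $\psi_z^H=(Q_z\omega)^\flat$.

**Proposition 8.** *Let $z\in\mathfrak a^N$ and $\mu\in\mathcal M$. Then $\mu z\star f^0$ is null, and*
$$\partial O(\gamma,\mu z\star f^0)=\mathrm{Orb}\big(\delta,\ \mu\star(\psi_z+z\star\psi)\big)\quad\text{on }B(V(v)_\infty).$$
*This derivative vanishes on every other $B(V')$ with $V'\ne V_\infty$.*

*Proof.* The function $z\star f^0$ matches $z\star1=0$, so it is null. By Lemma 7 we may assume $\mu=1$.

If $f''$ is supported above $B(V')$, then (6) only requires that $O(\cdot,f')$ vanish on $B(V')$. So it applies to $f^0$. The differential operator $z^\vee$ preserves supports. The argument of Lemma 7 therefore shows that $\partial O(\cdot,z\star f^0)$ is obtained by applying $z$ to (5), viewed as a function on $G^{V'}_{\rm rs}$.

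Finally, $(z\star\mathrm{Int})(\delta)=\int_{D_H}\delta^*(z\star g_0)$. For rs $\delta$, the submanifold $\delta D_H$ avoids $D_H$ and meets the support of $g_0$ in a compact set. Off $D_H$ we have $dd^cg_0=\omega$. By Lemma 6 and Stokes' theorem, the integral equals $\int_{D_H}\delta^*Q_z\omega=\mathrm{Orb}(\delta,\psi_z)$. ∎

**Lemma 9.** *The multiplier of (I4) can be chosen of the form*
$$\mu=T'_\infty+\sum_jT'_j\,\mu_jz_j,\qquad T'_\infty,T_j'\in\mathbb T',\quad\mu_j\in\mathcal M,\quad z_j\in\mathfrak a^N.$$

*Proof.* We first show that $\mathcal M=\mathbf C+\mathfrak a\mathcal M$. Let $\widetilde{\mathcal M}$ be defined by the same growth conditions, without Weyl invariance. For $m\in\widetilde{\mathcal M}$ and any point $\lambda'$,
$$m(\lambda)-m(\lambda')=\sum_i(\lambda_i-\lambda_i')\int_0^1(\partial_im)(\lambda'+t(\lambda-\lambda'))\,dt .$$
Tubes are convex, so Cauchy's estimates show that the integrals lie in $\widetilde{\mathcal M}$.

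As $\lambda_0$ is regular, $\mathfrak a$ generates the ideal of the reduced Weyl orbit of $\lambda_0$. By the Chinese remainder theorem, $\mathfrak a\widetilde{\mathcal M}$ consists of all functions in $\widetilde{\mathcal M}$ vanishing on this orbit. Averaging over the Weyl group proves the claim.

Now write the multiplier of (I4) as $T'-m$, with $T'\in\mathbb T'$ and $m\in\mathbb T'\otimes\mathfrak a\mathcal M$. Its multiple $T'^N-m^N$ has the required form and still takes the value $1$ at $\Pi$. ∎

## 5. Proof of Theorem A

Choose $\mu$ as in Lemma 9, for the level of $f'^\infty$. Let $T_\infty$ and $S_j$ be the images of $T'_\infty$ and $T_j'$ in $\mathbb T$. Then $T_\infty(\pi)=1$. Put $T_0=T_{\rm fin}T_\infty$.

Given $T_1=T_{\rm fin}T\,T_\infty$ and $T_2\in T_0\mathbb T$, absorb $T_{\rm fin}T$ into $f_1$ and $T_2^\vee$ into $f_2$. This does not change the levels, so it does not affect $\mu$. Now $Z(f_1)$ is homologically trivial, and the cycles are $Z_1=Z(f_1*T_\infty)$ and $Z_2=Z(f_2)$.

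### 5.1. Differentiating the trace formula

Let $f'=\mu\star(f^0\otimes f'^\infty)$, and differentiate $I(f',s)$ termwise. Treat the archimedean places together as a single place $\infty$.

For rational $\gamma$, the pair $V_\gamma$ is coherent, so it differs from $V$ somewhere. Wherever it differs, the local orbital integral vanishes at $s=0$. Only orbits that differ at exactly one place contribute to the derivative. If that place is finite, the null functions $\mu_jz_j\star f^0$ contribute nothing.

By (I6), (5) and Proposition 8,
$$\frac{(-1)^n}4\mathscr L'(\tfrac12)J(f)=\sum_{v\nmid\infty}\partial I_v(f*T_\infty)+\sum_{v\mid\infty}A_v ,\tag{8}$$
where
$$\begin{aligned}A_v={}&\sum_\delta\big(\mathrm{Int}(\delta)+\mathrm{Orb}(\delta,\psi)\big)\,\mathrm{Orb}(\delta,f*T_\infty)\\&+\sum_j\sum_\delta\mathrm{Orb}\big(\delta,\mu_j\star(\psi_{z_j}+z_j\star\psi)\big)\,\mathrm{Orb}(\delta,f*S_j).\end{aligned}$$
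Here $\delta$ runs over the rational rs orbits for $V(v)$.

By (1) and (I2), it remains to prove
$$A_v=\operatorname{vol}(K)\,\langle Z_1,Z_2\rangle_v\qquad(v\mid\infty).\tag{9}$$

### 5.2. The archimedean height

Fix $v\mid\infty$, and now write $G,H$ for the groups of $V(v)$. At the place of $F$ above $v$,
$$X_K(\mathbf C)=G(F_0)\backslash D\times G(\mathbf A^\infty)/K,$$
compatibly with $Y$ and with Hecke operators. This can be read off from the moduli spaces of [RSZ], which are products of $X_K$ with finite schemes. A complex point $(A_0,A)$ gives the hermitian space $\operatorname{Hom}_F(H_1(A_0),H_1(A))$. The level structure and the Kottwitz condition identify it with the nearby space, and the embedding is $A\mapsto A\times A_0$.

Let $M$ be the quotient of $G(F_0)\backslash G(\mathbf A)/K$ by the compact factors at infinity. It is a compact manifold with an action of $G^{(v)}$. For $\varphi\in\mathcal S(G^{(v)})$ and $w\in C^\infty(M)$, put
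$$\Theta(\varphi)(x)=\sum_{\delta\in H(F_0)\backslash G(F_0)}\varphi^H(\delta x_v)\,f_1^H(\delta x^\infty),$$
$$P(w)=\int_{H(F_0)\backslash H_v\times G(\mathbf A^\infty)}w(h,x)\,f_2^H(x)\,dh\,dx .$$
The map $\Theta:\mathcal S(G^{(v)})\to C^\infty(M)$ is continuous and equivariant. The functional $P$ is a measure on $M$. For a form $\beta$ on $X_K(\mathbf C)$, we have $P(\beta^\flat)=\operatorname{vol}(K)\int_{Z_2}\beta$.

Unfolding gives, for $T\in\mathbb T$,
$$P(\Theta(\varphi)*T)=\sum_{\delta}\mathrm{Orb}(\delta,\varphi)\,\mathrm{Orb}(\delta,f*T).\tag{10}$$
Only rs orbits occur. Indeed, a contributing $\delta$ has trivial stabilizer by the condition at $v_+$. It is semisimple because $G$ is compact at another real place.

By the Dixmier–Malliavin theorem, every element of $C^\infty(M)$ is a finite sum of convolutions $w*\varphi$. Let $m\in\mathcal M$ act by $m\star(w*\varphi)=w*(m\star\varphi)$. This is well defined, since it acts by a scalar on each irreducible summand of $L^2(M)$. It commutes with $\Theta$, with Hecke operators, and with invariant differential operators. Thus $\mu=T_\infty+\sum S_j\mu_jz_j$ acts on $C^\infty(M)$ and on forms.

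Let $g_1$ and $\omega_1$ be the locally finite sums $\sum_\delta f_1^H(\delta x^\infty)\,\delta^*g_0$ and $\sum_\delta f_1^H(\delta x^\infty)\,\delta^*\omega$. Then $dd^cg_1+\delta_{Z(f_1)}=\omega_1$, and $\omega_1$ is exact. Hodge theory gives a smooth form $\xi$ with $dd^c\xi=\omega_1$, namely a constant multiple of $\partial^*\bar\partial^*\Delta^{-2}\omega_1$.

The current $(g_1-\xi)*T_\infty$ is a Green current for $Z_1$ with zero curvature. Unfolding as in (10),
$$\operatorname{vol}(K)\langle Z_1,Z_2\rangle_v=\sum_\delta\mathrm{Int}(\delta)\,\mathrm{Orb}(\delta,f*T_\infty)-P(\xi^\flat*T_\infty).$$

Next, $\Theta(\psi_{z_j})=(Q_{z_j}\omega_1)^\flat$. By Lemma 6, $Q_{z_j}\omega_1$ differs from $z_j\star\xi$ by an element of $\operatorname{im}\partial+\operatorname{im}\bar\partial$. This subspace is preserved by $\mu_j$ and $S_j$, and its elements integrate to zero over $Z_2$. Substituting (10) into the definition of $A_v$, we obtain
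$$A_v-\operatorname{vol}(K)\langle Z_1,Z_2\rangle_v=P\big(\mu\star(\Theta(\psi)+\xi^\flat)\big).\tag{11}$$

### 5.3. The correction vanishes

Let $W\subset L^2(M)$ be the closure of the image of $\Theta$. It is stable under $G^{(v)}$.

**Lemma 10.** *We have $P(\mu\star w)=0$ for every smooth vector $w\in W$.*

*Proof.* First let $w=\Theta(\varphi)$, where $\varphi$ is matched by some $f''_v$. Put
$$f''=f''_v\otimes\bigotimes_{u\mid\infty,\ u\ne v}f^0_u\otimes f'^\infty .$$
By (10) and (I3), $P(\mu\star w)=I(\mu\star f'',0)$. This is zero by (I6). By (I5) and continuity, the same holds for all $\varphi\in\mathcal S(G^{(v)})$.

By Dixmier–Malliavin, a general smooth vector is a finite sum of terms $w'*\varphi$ with $w'\in W$. For fixed $\varphi$, the functional $w'\mapsto P(\mu\star(w'*\varphi))$ is continuous on $L^2(M)$, because the multipliers can be placed on $\varphi$. It vanishes on the image of $\Theta$, since $\Theta(\varphi')*\varphi=\Theta(\varphi'*\varphi)$. Hence it vanishes on $W$. ∎

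The coefficient functions of $\omega_1$ lie in the image of $\Theta$. The orthogonal projection onto $W$ commutes with $G^{(v)}$, hence with $\partial^*$, $\bar\partial^*$ and $\Delta$. So $\xi^\flat$ is a smooth vector of $W$.

By Lemma 10, the right side of (11) is zero. This proves (9), and with it Theorem A. ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Suppose that $Z(f_1)$ vanishes in the localization at $\mathfrak m$. Then $Z(f_1*T)$ is rationally trivial for some $T\notin\mathfrak m$. Apply Theorem A with $T_1=TT_0$ and $T_2=T_0$. The left side lies in $\Lambda_\Sigma$ by the product formula. The number $T_1(\pi)T_2(\pi)J(f_1*f_2^\vee)$ is non-zero, and it is algebraic by [DZ, §4.2]. Hence $\mathscr L'(\frac12)\in\Lambda_\Sigma$, a contradiction.

For the last assertion take $\Sigma=\emptyset$. Since $T_{\rm fin}$ kills $H^{2n}(X_K)$, the groups $\mathrm{CH}^n$ and $(\mathrm{CH}^n)^0$ have the same localization at $\mathfrak m$. ∎

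*Proof of Corollary C.* Under (BB), the limit over $K$ of the $\mathfrak m$-parts of the Chow groups is a semisimple representation of $G(\mathbf A^\infty)$. Its constituents occur in $H^{2n-1}$. By [DZ, §2.5], they lie in the $L$-packet of $\pi^\vee$. The dual appears because Hecke operators act on the right.

The map $f_1^H\mapsto Z(f_1)_{\mathfrak m}$ is an equivariant map on $C_c^\infty(H(\mathbf A^\infty)\backslash G(\mathbf A^\infty))$. By the local Gan–Gross–Prasad theorem and multiplicity one [DZ, §2.4], it factors through the unique quotient isomorphic to $\pi^\vee$. Likewise $f_2^H\mapsto Z(f_2)_{\mathfrak m^\vee}$ factors through $\pi$.

By the projection formula, $\operatorname{vol}(K)\langle\,,\rangle$ is independent of $K$ and is $G(\mathbf A^\infty)$-invariant. So the left side of the asserted formula is an invariant pairing on $\pi^\vee\times\pi$. So is $J(f_1*f_2^\vee)$. Such pairings are unique up to a scalar, and Theorem A applied to a triple from (I1) determines the scalar. ∎

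## References

[AG] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009), Appendix B.

[Be] A. Beilinson, *Height pairing between algebraic cycles*, Lecture Notes in Math. 1289 (1987).

[BGS] J.-M. Bismut, H. Gillet, C. Soulé, *Complex immersions and Arakelov geometry*, The Grothendieck Festschrift I (1990).

[BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, *Isolation of cuspidal spectrum, with application to the Gan–Gross–Prasad conjecture*, Ann. of Math. 194 (2021).

[BP1] R. Beuzart-Plessis, *Comparison of local relative characters and the Ichino–Ikeda conjecture for unitary groups*, J. Inst. Math. Jussieu 20 (2021).

[BP2] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, Invent. Math. 225 (2021).

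[Br] R. Branchereau, *The Kudla–Millson form via the Mathai–Quillen formalism*, Canad. J. Math. (2024).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. reine angew. Math. 387 (1988).

[CO] W. Casselman, M. S. Osborne, *The $\mathfrak n$-cohomology of representations with an infinitesimal character*, Compositio Math. 31 (1975).

[DZ] D. Disegni, W. Zhang, *Gan–Gross–Prasad cycles and derivatives of $p$-adic $L$-functions*, arXiv:2410.08401.

[GGP] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GS] L. García, S. Sankaran, *Green forms and the arithmetic Siegel–Weil formula*, Invent. Math. 215 (2019).

[GZ] B. Gross, D. Zagier, *Heegner points and derivatives of $L$-series*, Invent. Math. 84 (1986).

[KM] S. Kudla, J. Millson, *The theta correspondence and harmonic forms I*, Math. Ann. 274 (1986).

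[KMe] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

[LL] C. Li, Y. Liu, *Chow groups and $L$-derivatives of automorphic motives for unitary groups*, Ann. of Math. 194 (2021).

[LMZ] Y. Luo, A. Mihatsch, Z. Zhang, *Unitary Shimura varieties at ramified primes and arithmetic transfer*, arXiv:2504.17484.

[MQ] V. Mathai, D. Quillen, *Superconnections, Thom classes, and equivariant differential forms*, Topology 25 (1986).

[MSY] A. Mihatsch, S. Sankaran, T. Yang, *Gaussian test functions and Jacquet–Rallis transfer*, arXiv:2508.12598.

[MZ] A. Mihatsch, W. Zhang, *On the arithmetic fundamental lemma conjecture over a general $p$-adic field*, J. Eur. Math. Soc. (2024).

[P] *Periods of diagonal Green currents and derivatives of Jacquet–Rallis orbital integrals*, arXiv:2612.07621.

[RSZ] M. Rapoport, B. Smithling, W. Zhang, *Arithmetic diagonal cycles on unitary Shimura varieties*, Compositio Math. 156 (2020).

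[X1] H. Xue, *Arithmetic theta lifts and the arithmetic Gan–Gross–Prasad conjecture for unitary groups*, Duke Math. J. 168 (2019).

[X2] H. Xue, *On the global Gan–Gross–Prasad conjecture for unitary groups: approximating smooth transfer of Jacquet–Rallis*, J. reine angew. Math. 756 (2019).

[YZZ] X. Yuan, S. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184 (2013).

[Z1] W. Zhang, *On arithmetic fundamental lemmas*, Invent. Math. 188 (2012).

[Z2] W. Zhang, *Weil representation and arithmetic fundamental lemma*, Ann. of Math. 193 (2021).

[ZZ] Z. Zhang, *Maximal parahoric arithmetic transfers, resolutions and modularity*, Duke Math. J. (2025).
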